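# The real τ-conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Koiran's real τ-conjecture asserts that a nonzero sum of $k$ products of $m$ real polynomials, each with at most $t$ monomials, has at most $(kmt)^{O(1)}$ real roots. We disprove it. For every $m=2^L\ge 256$ and all large $n$, we construct a sum of $n$ products of $m$ polynomials with at most $n$ monomials each that has at least $n^{L/4-2}$ distinct positive roots. The same construction disproves the τ-conjecture for Newton polygons. The real τ-conjecture also fails for polynomials of the form $f_1\cdots f_m+1$ and for sums of products of binomials.

## 1. Introduction

A polynomial is *$t$-sparse* if it has at most $t$ monomials. Koiran [8, Conjecture 3] proposed the following extension of Descartes' rule of signs.

**Real τ-conjecture.** If
$$f=\sum_{i=1}^k\prod_{j=1}^m f_{ij}\tag{1}$$
is nonzero and every $f_{ij}\in\mathbb R[X]$ is $t$-sparse, then the number of distinct real roots of $f$ is bounded by a polynomial in $kmt$.

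He showed that the conjecture implies that the permanent is not in $\mathsf{VP}^0$. Tavenas [13] showed that it implies $\mathsf{VP}\ne\mathsf{VNP}$ over $\mathbb C$, and that a bound polynomial in $k$, $t$ and $2^m$ would suffice.

Koiran, Portier, Tavenas and Thomassé [10] proposed the *τ-conjecture for Newton polygons*: if the $f_{ij}$ in (1) are $t$-sparse bivariate polynomials, then the Newton polygon of $f$ has $(kmt)^{O(1)}$ vertices. This also implies $\mathsf{VP}\neq\mathsf{VNP}$.

### Previous results

Descartes' rule proves the real τ-conjecture for $k=1$ and gives the bound $O(kt^m)$ in general. Koiran singled out $k=2$ as the first open case. The main later results are these.

- Koiran, Portier and Tavenas [9], improving on [3], proved the bound $t^{O(mk^2)}$ for sums of $k$ products of powers of $m$ fixed $t$-sparse polynomials.
- Briquel and Bürgisser [1] proved the conjecture on average. For any supports and independent Gaussian coefficients, the expected number of real roots is $O(km^2t)$.
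- Hrubeš showed that the conjecture implies angular equidistribution of complex roots [5] and implies the conjecture for Newton polygons [6].
- For Newton polygons, [10] gives the bound $O(kt^{2m/3})$ for $m\ge2$, and the bound $kmt$ when no cancellation occurs. Hrubeš and Yehudayoff [7] proved a linear bound for all monotone formulas.

Superpolynomially large Newton polygons were known for algebraic branching programs, through the parametric shortest path examples of Carstensen [2] (see also [7, 12]). Those examples are not known to have polynomial-size representations of the form (1). To my knowledge, no superpolynomial lower bound was known for either conjecture.

### New results

Logarithms are in base 2, and $[m]=\{1,\dots,m\}$.

**Theorem 1.** *Let $L\ge8$, $m=2^L$ and $n\ge 2^{m^{2m}}$ be integers.*

*(a) There are $n$-sparse polynomials $f_{ij}\in\mathbb Z[X]$ such that $\sum_{i=1}^n\prod_{j=1}^m f_{ij}$ changes sign at least $n^{L/4-2}$ times on $(0,\infty)$.*

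*(b) Over every field with at least $n$ elements, there are $n$-sparse bivariate polynomials $f_{ij}$ such that the Newton polygon of $\sum_{i=1}^n\prod_{j=1}^m f_{ij}$ has at least $n^{L/4-2}$ vertices.*

Since $L$ is arbitrary, both conjectures are false. Fixing $L$ and letting $n$ grow shows more: no bound $\varphi(m)(kt)^C$ holds, for any function $\varphi$ and any absolute constant $C$. In particular, Tavenas's version is false.

Taking $n=2^{m^{2m}}$ gives expressions of size $s=kmt$ with at least
$$s^{(1/8-o(1))\log\log\log s}$$
distinct real roots.

The conjecture is trivially true for bounded $m$. Bounding either of the other two parameters does not save it.

**Theorem 2.** *The real τ-conjecture is false for each of the following classes:*

*(a) signed sums of $m$-th powers of sparse polynomials;*

*(b) polynomials $f_1\cdots f_m+1$ with sparse $f_j$, and hence for $k=2$;*

*(c) sums of products of binomials, that is, for $t=2$.*

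Both theorems come from a lower bound for a parametric knapsack problem with small weights. An *$(m,n)$-instance* consists of

- nonempty sets $\mathcal X_1,\dots,\mathcal X_m$, each of size at most $n$;
- functions $\alpha_z,\kappa_z,h_z:\mathcal X_z\to\mathbb Z_{\ge0}$ for $z\in[m]$;
- an integer $H$.

For $\mathbf x=(x_1,\dots,x_m)\in\prod_z\mathcal X_z$, put $\alpha(\mathbf x)=\sum_z\alpha_z(x_z)$, and define $\kappa(\mathbf x)$ and $h(\mathbf x)$ likewise. We require $h(\mathbf x)<n$ for every $\mathbf x$. There is no bound on $\alpha$ or $\kappa$.

A tuple $\mathbf x$ is *feasible* if $h(\mathbf x)=H$. It is *exposed* if, for some real $\lambda$, it is the unique maximizer of $\lambda\alpha-\kappa$ among feasible tuples.

**Theorem 3.** *For $L,m,n$ as in Theorem 1, some $(m,n)$-instance has at least $n^{L/4-3/2}$ exposed tuples.*

The exponent $\Omega(\log m)$ in Theorem 3 is optimal up to a constant factor. Section 5 proves this and lists the weaker conjectures that these examples do not refute.

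**Sources of ideas.** Reading successive digits of a parameter with costs on separated scales is inspired by [2, 12]. The proof also uses Lagrange multipliers, the evaluation and interpolation identity behind Toom–Cook multiplication, and Ben-Or's extraction of a coefficient by interpolation. The passage from vertices to real roots is a variant of the one in [6]. Theorem 2(a) uses polarization as in [10], and Theorem 2(b) adapts a device of Kumar [11]. All proofs are self-contained.

## 2. Theorem 3 implies Theorem 1

Take an instance as in Theorem 3. Let $\mathbf x^1,\dots,\mathbf x^N$ be its exposed tuples, exposed by $\lambda_1,\dots,\lambda_N$. These parameters are distinct, so we may assume $\lambda_1<\dots<\lambda_N$.

For each $z$ and each $x\in\mathcal X_z$, choose an independent uniform sign $s_z(x)\in\{\pm1\}$. Put $s(\mathbf x)=\prod_zs_z(x_z)$. Two distinct tuples receive opposite signs with probability $1/2$. We can therefore fix the signs so that $s(\mathbf x^1),\dots,s(\mathbf x^N)$ has at least
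$$(N-1)/2\ge n^{L/4-2}$$
sign changes.

Define
$$g_z(X,Y,Z)=\sum_{x\in\mathcal X_z}s_z(x)X^{\alpha_z(x)}Y^{\kappa_z(x)}Z^{h_z(x)}.$$
The coefficient of $Z^H$ in $\prod_zg_z$ is
$$G(X,Y)=\sum_{\mathbf x\text{ feasible}}s(\mathbf x)X^{\alpha(\mathbf x)}Y^{\kappa(\mathbf x)}.$$
The product has degree less than $n$ in $Z$. Interpolation at any $n$ distinct field elements $\zeta_1,\dots,\zeta_n$ thus gives scalars $b_i$ with
$$G(X,Y)=\sum_{i=1}^n b_i\prod_{z=1}^m g_z(X,Y,\zeta_i).\tag{2}$$
After absorbing $b_i$ into one factor, this is a sum of $n$ products of $m$ polynomials that are $n$-sparse.

For each $j$, the tuple $\mathbf x^j$ is the only feasible tuple with exponent pair $(\alpha(\mathbf x^j),\kappa(\mathbf x^j))$. The corresponding coefficient of $G$ is therefore $\pm1$. This pair uniquely maximizes a linear form on the support of $G$, so it is a vertex of the Newton polygon. This proves (b).

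For (a), use (2) over $\mathbb Q$ and put $f(X)=G(X,1/T)$ for a large integer $T$. Then
$$f(T^{\lambda_j})=\sum_{\mathbf x\text{ feasible}}s(\mathbf x)\,T^{\lambda_j\alpha(\mathbf x)-\kappa(\mathbf x)}.$$
If $T$ is large enough, then for every $j$ the term of $\mathbf x^j$ dominates, and $f(T^{\lambda_j})$ has sign $s(\mathbf x^j)$. So $f$ has the required sign changes. Multiplying every factor by a common denominator makes all coefficients integers. ∎

## 3. Proof of Theorem 3

### 3.1. Plan

We encode a long string of digits $y$ in the parameter $\lambda$. We also attach to $y$ a much shorter list of real numbers, called *prices*, which will act as Lagrange multipliers.

The set $\mathcal X_z$ will consist of guesses for a small amount of information about $y$. The correct guess will uniquely maximize an objective that is affine in $\lambda$ and the prices, with small integer coefficients on the prices. Together, the $m$ correct guesses determine $y$.

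Because there are few prices, many strings $y$ give the same total vector of price coefficients. We make this vector the knapsack constraint. On feasible tuples the prices then contribute a constant, and only $\lambda$ matters.

The difficulty is to manage with few prices. To read a digit from $\lambda$, one must subtract the preceding digits, and the prices supply the quantity to subtract. We divide the digits into $L$ levels and let each price carry $L$ superposed signals, one per level, of decreasing magnitude. To use a weak signal, a guess must contain enough information to cancel the stronger signals in the same price. That information is read from other prices, which creates further requirements of the same kind. The following design keeps the total requirement small.

### 3.2. A design on words

Put
$$Q=m^{m/2},\qquad q=Q/2,\qquad d_a=2^{L-a}\quad(a\in[L]).$$
Fix any identification of $[Q]$ with the set of words of length $m/2$ over the alphabet $[m]$. For a letter $z\in[m]$ and a *level* $a\in[L]$, let
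$$A_a(z)=\{u\in[Q]:\ z\text{ occurs among the first }d_a\text{ letters of }u\}.$$

Let $W$ be the set of words of length $m$, so that $|W|=Q^2$. Define a bijection $\pi_a:[Q]\times[Q]\to W$ by inserting the first word into the second after its $d_a$-th letter:
$$\pi_a(u,v)=v_1\cdots v_{d_a}\;u\;v_{d_a+1}\cdots v_{m/2}.$$

**Lemma 4.**

*(i) We have $A_1(z)\supseteq\dots\supseteq A_L(z)$, and every $u\in[Q]$ lies in $A_L(z)$ for some $z$.*

*(ii) We have $\sum_{a=1}^L|A_a(z)|\le Q$.*

*(iii) If $b<a$, $\pi_a(u,v)=\pi_b(u',v')$ and $u\in A_a(z)$, then $v'\in A_b(z)$.*

*Proof.* For (i), the $d_a$ decrease, and we may take $z$ to be the first letter of $u$.

For (ii), $|A_a(z)|\le d_aQ/m$ and $\sum_ad_a<m$.

For (iii), the letter $z$ occurs among the first $2d_a\le d_b$ letters of $\pi_a(u,v)$. The first $d_b$ letters of $\pi_b(u',v')$ are the first $d_b$ letters of $v'$. ∎

### 3.3. Messages and prices

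A *packet* is a pair $c=(a,u)\in[L]\times[Q]$, and its level is $a$. We identify it with the integer $(a-1)Q+u\in[LQ]$. Packets of lower level therefore come first.

Let $B$ be a positive integer, to be chosen in Section 3.6. A *message* is an array
$$y=(y_{c,p}),\qquad c\in[LQ],\quad 0\le p<q,\quad y_{c,p}\in\{0,\dots,B-1\}.$$
There are $B^{LQ^2/2}$ messages. Put
$$Y_c(\xi)=\sum_{p=0}^{q-1}y_{c,p}\,\xi^p.$$
The integers $Y_c(i)$, for $i\in[Q]$, are the *shares* of packet $c$. They lie in $\{0,\dots,D-1\}$, where $D=BQ^q$.

Let $\varepsilon\in(0,1)$ be rational. It will be chosen sufficiently small after $L$ and $B$ are fixed. **Constants in $O(\cdot)$ in this section depend only on $L$ and $B$, and not on $\varepsilon$ or $y$.** Define
$$\lambda(y)=\sum_{c=1}^{LQ}\varepsilon^{cq}\,Y_c(\varepsilon),$$
and introduce the scales
$$E=q(LQ+2),\qquad \gamma_c=\varepsilon^{cE},\qquad\theta_c=\varepsilon^{(c+1)E-1}.$$
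For every packet $c$ and $0\le p<q$ we have $E-1-cq-2p\ge1$. Hence
$$\theta_c\le\varepsilon\cdot\gamma_c\varepsilon^{cq+2p},\qquad \gamma_{c+1}=\varepsilon\theta_c,\qquad\theta_{c+1}\le\varepsilon\theta_c.\tag{3}$$

Let $\ell_1,\dots,\ell_Q\in\mathbb Q[\xi]$ be the Lagrange basis polynomials for the nodes $1,\dots,Q$. Note that $\ell_i(\varepsilon)=O(1)$. For a packet $c$ and $i\in[Q]$, put
$$P_{c,i}(y)=\gamma_c\,\ell_i(\varepsilon)\sum_{e<c}\varepsilon^{eq}\,Y_e(i),\tag{4}$$
where $e$ ranges over packets. For $0\le p<q$, the polynomial $\xi^pY_e(\xi)$ has degree less than $Q$. Lagrange interpolation therefore gives
$$\sum_{i=1}^Q i^pP_{c,i}(y)=\gamma_c\,\varepsilon^p\sum_{e<c}\varepsilon^{eq}\,Y_e(\varepsilon).\tag{5}$$
So the $P_{c,i}$ together supply multiples of the part of $\lambda$ that precedes packet $c$, although each involves only shares with the single index $i$.

We define $2Q^2$ prices, two for each $w\in W$:
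$$\mu_w(y)=-\sum_{\substack{a,u,i\\ \pi_a(u,i)=w}}P_{(a,u),i}(y),\qquad\quad
\nu_w(y)=\sum_{\substack{a,u,i\\ \pi_a(i,u)=w}}\theta_{(a,u)}\,Y_{(a,u)}(i).\tag{6}$$
Each sum has exactly one term for each level. The arguments of $\pi_a$ appear in opposite orders in the two sums.

### 3.4. Queries

A *query* $\rho$ has an integer *value* $V_\rho(y)$, a positive *amplitude* $\omega_\rho$, and a *reading* $S_\rho(y)$. There are two kinds of query for each packet $c=(a,u)$.

- The *digit query* $\rho=(c,p)$, for $0\le p<q$, has
$$V_\rho=y_{c,p},\qquad\omega_\rho=\gamma_c\varepsilon^{cq+2p},\qquad S_\rho=\gamma_c\varepsilon^p\lambda+\sum_{i=1}^Qi^p\mu_{\pi_a(u,i)}.$$
- The *share query* $\rho=\langle c,i\rangle$, for $i\in[Q]$, has
$$V_\rho=Y_c(i),\qquad\omega_\rho=\theta_c,\qquad S_\rho=\nu_{\pi_a(i,u)}.$$

For a letter $z\in[m]$, let $R_z$ consist of

- all digit queries $((a,u),p)$ with $u\in A_a(z)$, and
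- all share queries $\langle(a,u),i\rangle$ with $i\in A_a(z)$.

By Lemma 4(i), every digit query belongs to some $R_z$. By Lemma 4(ii),
$$|R_z|=(q+Q)\sum_a|A_a(z)|\le2Q^2.\tag{7}$$

The next lemma is the main step. Every unwanted term in a reading from $R_z$ is either negligible, or is a multiple of a value that $R_z$ reads at an amplitude much larger than the multiplier.

**Lemma 5.** *Fix $z\in[m]$. There are rational numbers $\beta_{\rho\sigma}$, for $\rho,\sigma\in R_z$, which do not depend on $y$, such that for every message $y$ and every $\rho\in R_z$,*
$$S_\rho(y)=\omega_\rho V_\rho(y)+\sum_{\sigma\in R_z}\beta_{\rho\sigma}V_\sigma(y)+r_\rho(y),\tag{8}$$
*where $\beta_{\rho\sigma}=O(\varepsilon\omega_\sigma)$ and $r_\rho(y)=O(\varepsilon\omega_\rho)$.*

*Proof.* We expand each reading into $O(1)$ terms and assign each term to one of the three parts of (8).

**Digit queries.** Let $\rho=(c,p)$ with $c=(a,u)$ and $u\in A_a(z)$. By (5), the level-$a$ terms of the prices cancel the part of $\lambda$ that precedes $c$. Thus
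$$S_\rho=\gamma_c\varepsilon^p\sum_{e\ge c}\varepsilon^{eq}Y_e(\varepsilon)\;-\;\sum_{i=1}^Q\sum_{b\ne a}i^pP_{(b,u'),i'},\tag{9}$$
where $(u',i')$ is determined from $i$ and $b$ by $\pi_b(u',i')=\pi_a(u,i)$.

In the first sum of (9), the digit $y_{e,p'}$ has coefficient $\gamma_c\varepsilon^{eq+p+p'}$. There are three cases.

1. If $e=c$ and $p'=p$, the term is $\omega_\rho V_\rho$.
2. If $e=c$ and $p'<p$, then $\sigma=(c,p')$ lies in $R_z$. The coefficient of $V_\sigma$ is $\varepsilon^{p-p'}\omega_\sigma\le\varepsilon\omega_\sigma$, and it goes into $\beta_{\rho\sigma}$.
3. Otherwise $eq+p'>cq+p$. The term is $O(\varepsilon\omega_\rho)$ and goes into $r_\rho$.

In the second sum of (9), write $c'=(b,u')$. There are two cases.

4. If $b>a$, then $c'>c$. By (4) and (3), the term is $O(\gamma_{c+1})=O(\varepsilon\omega_\rho)$. It goes into $r_\rho$.
5. If $b<a$, Lemma 4(iii) gives $i'\in A_b(z)$. By (4), the term is a linear combination of the shares $Y_e(i')$ with $e<c'$. Each such $e$ has level at most $b$, so $\sigma=\langle e,i'\rangle$ lies in $R_z$ by Lemma 4(i). The coefficient of $V_\sigma$ is
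$$O(\gamma_{c'})=O(\gamma_{e+1})=O(\varepsilon\theta_e)=O(\varepsilon\omega_\sigma),$$
and it goes into $\beta_{\rho\sigma}$.

**Share queries.** Let $\rho=\langle c,i\rangle$ with $c=(a,u)$ and $i\in A_a(z)$. By (6),
$$S_\rho=\omega_\rho V_\rho+\sum_{b\ne a}\theta_{c'}Y_{c'}(i'),$$
where $c'=(b,u')$ and $\pi_b(i',u')=\pi_a(i,u)$. Again there are two cases.

6. If $b>a$, the term is $O(\theta_{c+1})=O(\varepsilon\omega_\rho)$. It goes into $r_\rho$.
7. If $b<a$, Lemma 4(iii) gives $u'\in A_b(z)$. So all digit queries $\sigma=(c',p')$ lie in $R_z$. The term equals $\sum_{p'}\theta_{c'}(i')^{p'}y_{c',p'}$. By (3), the coefficient of each $V_\sigma$ is $O(\varepsilon\omega_\sigma)$, and it goes into $\beta_{\rho\sigma}$.

All coefficients in cases 2, 5 and 7 are rational and independent of $y$. ∎

### 3.5. Decoding by maximization

Let $\mathcal X_z$ be the set of integer vectors $x=(x_\rho)_{\rho\in R_z}$ with $0\le x_\rho<B$ for digit queries and $0\le x_\rho<D$ for share queries. For each message $y$, it contains the vector of correct values
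$$V^z(y)=(V_\rho(y))_{\rho\in R_z}.$$
Define
$$\kappa_z(x)=\frac12\sum_{\rho\in R_z}\omega_\rho x_\rho^2+\sum_{\rho,\sigma\in R_z}\beta_{\rho\sigma}x_\rho x_\sigma,\qquad
\Phi_{z,y}(x)=\sum_{\rho\in R_z}x_\rho S_\rho(y)-\kappa_z(x).$$
The function $\kappa_z$ is rational-valued and does not depend on $y$.

**Lemma 6.** *If $\varepsilon$ is small enough, then for all $z$ and $y$ the unique maximizer of $\Phi_{z,y}$ on $\mathcal X_z$ is $V^z(y)$.*

*Proof.* Put $\delta=x-V^z(y)$. Substituting (8) gives
$$\Phi_{z,y}(x)=\sum_\rho\Big(\omega_\rho\big(x_\rho V_\rho-\tfrac12x_\rho^2\big)+x_\rho r_\rho\Big)-\sum_{\rho,\sigma}\beta_{\rho\sigma}x_\rho\delta_\sigma.$$
Therefore
$$\Phi_{z,y}(x)-\Phi_{z,y}(V^z(y))=\sum_\sigma\Big(-\tfrac12\omega_\sigma\delta_\sigma^2+\delta_\sigma\Big(r_\sigma-\sum_\rho\beta_{\rho\sigma}x_\rho\Big)\Big).$$
By Lemma 5, (7) and $0\le x_\rho<D$, there is a constant $C=C(L,B)$ with
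$$\Big|r_\sigma-\sum_\rho\beta_{\rho\sigma}x_\rho\Big|\le C\varepsilon\omega_\sigma.$$
Choose $\varepsilon<1/(2C)$. Since $\delta_\sigma$ is an integer, each summand with $\delta_\sigma\ne0$ is strictly negative. The other summands are zero. ∎

### 3.6. Eliminating the prices

Set
$$B=\left\lfloor\frac{n^{1/(2Q^2)}}{mLQ^q}\right\rfloor,\qquad K=mLD=mLQ^qB,$$
so that $K^{2Q^2}\le n$.

The hypothesis on $n$ says that $n\ge2^{Q^4}$. For $L\ge8$ we have $2mL\le Q^q$ and $L\log Q\le Q$. In particular,
$$n^{1/(2Q^2)}\ge2^{Q^2/2}\ge Q^Q\ge2mLQ^q.$$
Thus $B\ge2$ and $B\ge n^{1/(2Q^2)}Q^{-Q}$. The number of messages is therefore
$$B^{LQ^2/2}\ge n^{L/4}\,Q^{-LQ^3/2}\ge n^{L/4}\,2^{-Q^4/2}\ge n^{L/4-1/2}.\tag{10}$$
By (7), we also have $|\mathcal X_z|\le D^{2Q^2}\le n$. Now fix $\varepsilon$ as in Lemma 6.

Let $\mathbf p(y)\in\mathbb R^{2Q^2}$ be the vector of all prices $\mu_w(y)$ and $\nu_w(y)$. Each reading was defined as a fixed linear form in $\lambda$ and the prices. Collecting coefficients, we obtain
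$$\Phi_{z,y}(x)=\lambda(y)\,\alpha_z(x)+\mathbf p(y)\cdot\mathbf g_z(x)-\kappa_z(x),\tag{11}$$
where $\alpha_z(x)\in\mathbb Q_{\ge0}$ and $\mathbf g_z(x)\in\mathbb Z_{\ge0}^{2Q^2}$ do not depend on $y$.

Every entry of $\mathbf g_z(x)$ is less than $LD$. Indeed, each level contributes to the coefficient of $\mu_w$ either nothing or a single sum $\sum_px_{(c,p)}i^p<D$. Each level contributes to the coefficient of $\nu_w$ either nothing or a single entry $x_{\langle c,i\rangle}<D$.

Consequently, for every tuple $\mathbf x=(x_1,\dots,x_m)\in\prod_z\mathcal X_z$,
$$\mathbf g(\mathbf x):=\sum_z\mathbf g_z(x_z)\in\{0,\dots,K-1\}^{2Q^2}.$$
Let $h_z(x)$ be the integer whose base-$K$ digits are the entries of $\mathbf g_z(x)$. No carries occur in the sum $h(\mathbf x)=\sum_zh_z(x_z)$. So $h(\mathbf x)<K^{2Q^2}\le n$, and $h(\mathbf x)$ determines $\mathbf g(\mathbf x)$.

For a message $y$, put $\mathbf V(y)=(V^1(y),\dots,V^m(y))$. Every digit query belongs to some $R_z$, so distinct messages give distinct tuples. By (10) and the pigeonhole principle, there is an integer $H$ such that
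$$h(\mathbf V(y))=H$$
for at least $n^{L/4-3/2}$ messages $y$.

Fix one of these messages. By Lemma 6 and (11), $\mathbf V(y)$ is the unique maximizer over all tuples of
$$\sum_z\Phi_{z,y}(x_z)=\lambda(y)\,\alpha(\mathbf x)-\kappa(\mathbf x)+\mathbf p(y)\cdot\mathbf g(\mathbf x).$$
On the tuples with $h(\mathbf x)=H$, the last term is constant. Hence $\mathbf V(y)$ is the unique maximizer of $\lambda(y)\alpha-\kappa$ among those tuples.

Finally, multiply all $\alpha_z$ and $\kappa_z$ by a common positive denominator, and add a constant to each $\kappa_z$, so that they take values in $\mathbb Z_{\ge0}$. This changes no maximizer. We obtain an $(m,n)$-instance with at least $n^{L/4-3/2}$ exposed tuples. This proves Theorem 3, and with it Theorem 1. ∎

## 4. Proof of Theorem 2

Fix $L$ and let $f=\sum_{i=1}^n\prod_{j=1}^mf_{ij}$ be as in Theorem 1(a). Its sign changes are witnessed by nonzero values at finitely many positive points, so they survive small perturbations of those values.

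In each class we construct an expression with at least $n^{L/4-2}$ sign changes whose three size parameters have product $O_L(n^3)$. Since $L$ is arbitrary and $n$ can tend to infinity with $L$ fixed, this rules out every polynomial bound.

**(a)** Apply the polarization identity
$$2^mm!\,t_1\cdots t_m=\sum_{s\in\{\pm1\}^m}s_1\cdots s_m\,(s_1t_1+\dots+s_mt_m)^m$$
to each product. This gives
$$2^mm!\,f=\sum_{i=1}^{2^mn}e_iG_i^m,$$
where $e_i=\pm1$ and each $G_i$ is $mn$-sparse.

**(b)** As $\eta\to0^+$,
$$\frac1\eta\Big(\prod_i(1+\eta e_iG_i^m)-1\Big)\longrightarrow2^mm!\,f$$
pointwise. So for small $\eta>0$, the polynomial $\prod_i(1+\eta e_iG_i^m)-1$ has the required sign changes.

Since $m$ is even, $1+\eta e_iT^m$ is a product of $m/2$ real quadratics in $T$. A quadratic in $G_i$ is $(mn+1)^2$-sparse. Our polynomial thus has the form $F_1\cdots F_M-1$, where $M=2^{m-1}mn$ and each $F_j$ is $(mn+1)^2$-sparse. Its negative is $(-F_1)F_2\cdots F_M+1$.

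**(c)** Write $f_{ij}=M_1+\dots+M_r$ as a sum of $r\le n$ terms. Then
$$f_{ij}=\lim_{\eta\to0}\frac1\eta\Big(\prod_{l=1}^r(1+\eta M_l)-1\Big).$$
Replace each $f_{ij}$ by the expression under the limit, with $\eta$ small and nonzero. Expanding the $m$ differences in each product gives a sum of $2^mn$ products, each of at most $mn$ polynomials that are $2$-sparse. ∎

## 5. Limits of the method

The divide-and-conquer argument that Gusfield [4] used for parametric shortest paths shows that Theorem 3 has the right order of growth in the exponent.

**Proposition 7.** *A $(2^L,n)$-instance has at most $n(2n)^L$ exposed tuples.*

*Proof.* Choose $2^j$ of the sets $\mathcal X_z$ and an attainable total weight for them. The optimal value is a convex piecewise affine function of $\lambda$. Let $M_j$ be the largest number of pieces of any such function. Then $M_0\le n$.

Split $2^{j+1}$ sets into two halves. There are at most $n$ ways to divide the total weight between the halves. For each way, the optimal value is a sum of two convex functions with at most $M_j$ pieces each. It is therefore a maximum of at most $2M_j$ affine functions. Hence $M_{j+1}\le2nM_j$.

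Distinct exposed tuples give distinct pieces, so their number is at most $M_L\le n(2n)^L$. ∎

The examples in this paper leave two kinds of statement open.

The first kind concerns integer roots: the Shub–Smale τ-conjecture and Conjectures 1 and 2 of [8]. Our construction gives no control over the integrality of the roots.

The second kind consists of the weak bounds $2^{(\log kmt)^c}$ from [8] and $2^{(m+\log kt)^c}$ from [10], with $1<c<2$. These would still yield lower bounds for the permanent. By Theorem 1, any valid bound of the form $\varphi(m)(kt)^{C(m)}$, for real roots or for Newton polygons, must have $C(m)\ge\frac18\log m-O(1)$.
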